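\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\Hau}{\mathcal{H}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\EE}{\mathfrak{E}}
\newcommand{\OO}{\mathfrak{O}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cod}{\operatorname{cod}}
\newcommand{\Cod}{\operatorname{Cod}}
\newcommand{\Deg}{\operatorname{Deg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
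\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{section}{part}

\title[Finiteness and Codimension of Singularities]{Finiteness and Exact
Codimension \\ of the Singularities \\ in the Lower Dimensional Obstacle Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35}
\keywords{Thin obstacle problem, Signorini problem, degenerate points,
transversality, Hermite interpolation, weighted positivity}

\begin{document}

\begin{abstract}
We prove that, in every dimension and outside a set of data of infinite
codimension, the free boundary in the lower dimensional obstacle problem is
smooth except at finitely many points. More precisely, the frequency of a
point determines an integer multiplicity, and we find exactly which
collections of multiplicities can occur in generic $k$-parameter families of
solutions. In particular, no member of such a family has more than $k$
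degenerate points. We also show that arbitrary local solutions can be
prescribed to any finite order at finitely many points, with no degenerate
points elsewhere.

These results come from a nonlinear Hermite interpolation theorem. Its proof
rests on a new inequality of Monneau type, valid at every integer order for
the difference of two solutions.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{The lower dimensional obstacle problem}
Let $n\geq2$ and write $x=(x',x_n)\in\R^n$, $B_r^+=B_r\cap\{x_n>0\}$ and
$B_r'=B_r\cap\{x_n=0\}$. A function $u$ solves the \emph{lower dimensional
obstacle problem}, or \emph{Signorini problem}, with smooth obstacle $\phi$
if it is harmonic in $B_1^+$ and
$$
u\geq\phi,\qquad \partial_nu\leq0,\qquad (u-\phi)\,\partial_nu=0
\qquad\text{on }B_1'.
$$
Its \emph{free boundary} is the boundary of $\{u=\phi\}$ relative to $B_1'$.
Each point has a \emph{frequency} $\kappa$, which is the order of contact
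between $u$ and the obstacle. Near the \emph{regular} points, where
$\kappa=\frac32$, the free boundary is a smooth $(n-2)$-dimensional manifold
\cite{ACS,CSS,KPS,DS,JN,KRS}. All other free boundary points have
$\kappa\geq2$. We call a point of $B_1'$ \emph{degenerate} if $\kappa\geq2$
there, whether or not it belongs to the free boundary.

\subsection*{Recent developments}
Garofalo and Petrosyan \cite{GP} proved, by means of monotonicity formulas
of Weiss and Monneau type, that the points of even frequency have unique
blowups and lie on countably many $C^1$ manifolds. They closed their paper
by asking which other singularities occur and what the free boundary looks
like there.

Much has been learned since. For the zero obstacle the free boundary is
rectifiable \cite{FoS}, and finer descriptions of parts of it are given in
\cite{CSV,FJ,FSe,SY1}. At the same time, the singularities have turned out
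to be more varied than expected. There are homogeneous solutions of
frequency $\frac72$ that depend on three variables \cite{SY2}, frequencies
that do not occur in the plane \cite{FSa}, and free boundary points of
frequency $3$ \cite{FR}. The degenerate set can be as large as the regular
one, and for smooth obstacles it can be larger \cite{FRO}. No
classification is in sight.

As in the theory of singularities of smooth functions, one is thus led to
ask which singularities survive a perturbation of the data, and how many
parameters are needed to produce the others. The first question goes back
to a conjecture of Schaeffer on the classical obstacle problem, see
\cite{Mo,FRS} and the recent preprints \cite{Ki,Hu}. For the Signorini
problem it was taken up by Fern\'andez-Real and Ros-Oton \cite{FRO}. The
results closest to ours are those of Fern\'andez-Real and Torres-Latorre
\cite{FT} and of Carducci and Colombo \cite{CC}. They show that almost every
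member of a monotone family of solutions has no degenerate free boundary
points if $n\leq4$, and that these points form a set of dimension less than
$n-4$ if $n\geq5$.

\subsection*{Main results}
We answer both questions in all dimensions, in terms of the following
invariant. The \emph{multiplicity} $m$ of a point of frequency $\kappa$ is
$\kappa-1$ if $\kappa$ is an odd integer, and is the integer part of
$\kappa$ otherwise. Regular points have $m=1$, and degenerate points are
those with $m\geq2$. Theorem~\ref{thm:finite} says that \emph{every} member
of a generic $k$-parameter family of solutions satisfies
$$
\sum_{x\text{ degenerate}}\left[\binom{m(x)+n-2}{n-1}-(n-1)\right]\leq k.
$$
Each term of the sum is at least $1$. Hence there are at most $k$ degenerate
points, and their frequencies are bounded in terms of $k$. In this sense,
the data that produce infinitely many degenerate points, or a point of
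infinite frequency, have infinite codimension. Here a generic family is
obtained from an arbitrary one by adding a single small random harmonic
function to the boundary values. The case $k=0$ gives generic smoothness of
the free boundary in every dimension.

The inequality is optimal. By Theorem~\ref{thm:sharp}, each collection of
multiplicities for which the sum equals $k$ occurs in a $k$-parameter family
from which no small perturbation can remove it. The count is the same as for
zero sets of smooth functions of $n-1$ variables, where it follows from the
multijet transversality theorem \cite{GG}; see \cite{To} for the notion of
infinite codimension.

Theorem~\ref{thm:prescribe} concerns individual solutions with zero
obstacle. Given local solutions near finitely many points, there is a
solution in the whole ball that agrees with them to any given order and has
no degenerate points elsewhere. In particular, every homogeneous solution of
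degree at least $2$, however large its own degenerate set, is the blowup at
an isolated degenerate point. For minimal hypersurfaces, isolated
singularities with certain cylindrical tangent cones were constructed by
Sz\'ekelyhidi \cite{Sz}.

All three theorems follow from a nonlinear Hermite interpolation theorem,
Theorem~\ref{thm:hermite}. No classification or uniqueness of blowups at
nonintegral frequencies is needed. The starting point is the observation
that the difference $w$ of two solutions with the same obstacle satisfies
$w\,\partial_nw\geq0$ on $B_1'$. We prove that for every integer $m\geq1$ the
integral
$$
-\int w\,\partial_nw\,|x|^{2-n-2m}\,dx'
$$
is coercive, up to terms supported away from the origin, on harmonic
functions that vanish to order $m$ in a suitable sense
(Theorem~\ref{thm:monneau}). The Monneau type formula of \cite{GP} compares
a solution with a polynomial of even degree. The new inequality compares two
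solutions, neither of which needs to be homogeneous. Since it is linear in
the weight, it can also be summed over several points.

Several ideas in the proof have precedents. Weighted positivity was used by
Maz'ya \cite{Ma} for higher order equations and by Eilertsen \cite{Ei} for
the fractional Laplacian, with the fundamental solution as the weight; this
corresponds to $m=0$. The special role of integer exponents is visible in
the eigenvalue comparisons of \cite{CC,Hu}, and odd harmonic polynomials
serve as test functions in \cite[Appendix B]{FRS}. Our choice of
interpolation space is modelled on Phillips' extension of dissipative
operators \cite{Ph}.

\subsection*{Structure of the paper}
Part~\ref{part:one} concerns a single point.
\begin{itemize}
\item Sections~\ref{sec:norm} and \ref{sec:known} fix the setting and recall
the properties of the frequency.
\item Section~\ref{sec:monneau} states the Monneau type inequality, and
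Section~\ref{sec:monneau-proofs} proves it.
\item Section~\ref{sec:mult} turns a lower bound on the multiplicity into a
linear condition.
\end{itemize}
Part~\ref{part:several} concerns several points at once.
\begin{itemize}
\item The main theorems are stated in Section~\ref{sec:main}.
\item Sections~\ref{sec:stab} and \ref{sec:interp} establish the
interpolation theorem.
\item Section~\ref{sec:proofs} derives the other three theorems from it.
\end{itemize}

\part{One Point}\label{part:one}

\section{Normalization}\label{sec:norm}

Fix $0<R<1$ and put $K=\overline{B_R'}$. Let $\V$ be the space of functions
in $W^{1,2}(B_1^+)$ that vanish on $\partial B_1$, with inner product
$\langle z,\zeta\rangle=\int\nabla z\cdot\nabla\zeta$ and norm $\|z\|$. For
$\phi\in C^\infty(K)$ let $u_\phi$ be the element of least norm in
$\{u\in\V\mid u\geq\phi\text{ on }K\}$.

The number $\langle u_\phi,\zeta\rangle$ depends only on the trace of $\zeta$
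on $K$. We apply functionals with this property to smooth functions on $K$
by choosing any extension in $\V$. With this convention,
\begin{equation}\label{eq:vi}
\langle u_\phi,\zeta\rangle\geq0\ \text{ if $\zeta\geq0$ on $K$},\qquad
\langle u_\phi,u_\phi-\phi\rangle=0,\qquad
\|u_\phi\|\leq C\|\phi\|_{C^1}.
\end{equation}
The function $u_\phi$ solves the Signorini problem in $B_R^+$ and is locally
$C^{1,\alpha}$ up to $B_R'$, see \cite{Ca,CSS}. We study it at the points of
the open ball $B_R'$.

\begin{remark}\label{rem:data}
This setting includes the usual problem in $B_1^+$, with an obstacle $\phi$
and boundary values $g$ that are continuous and satisfy $g>\phi$ on
$\partial B_1'$. Let $G$ be the harmonic function in $B_1$, even in $x_n$,
with boundary values $g$. If $R$ is close to $1$, then $\phi-G<0$ outside
$B_R'$. Since $u_{\phi-G}\geq0$, the solution is $G+u_{\phi-G}$.

An entire function $\psi(x')$ has the even harmonic extension
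$$
\tilde\psi(x)=\sum_{j\geq0}\frac{(-1)^j}{(2j)!}\,x_n^{2j}\,
\Delta_{x'}^j\psi(x').
$$
For small $\psi$, adding $\psi$ to the obstacle is therefore equivalent to
subtracting $\tilde\psi$ from the boundary values and keeping the obstacle
fixed.
\end{remark}

We write $S=\partial B_1\cap\{x_n>0\}$, and $\nu$ for its outer conormal
along $\partial S$. The space of homogeneous harmonic polynomials of degree
$m$ splits as
$$
\HH_m=\EE_m\oplus\OO_m
$$
into those that are even and those that are odd in $x_n$. We identify them
with their restrictions to $S$, and denote their $L^2(S)$ norm by $|\cdot|$.
Finally, $T^m_{x_0}\phi$ is the even harmonic extension of the Taylor
polynomial of $\phi$ of degree $m$ at $x_0$.

\section{Known results}\label{sec:known}

Let $u=u_\phi$ and $x_0\in B_R'$. By Borel's lemma, $\phi$ has a smooth even
extension $\tilde\phi$ near $x_0$ whose Laplacian vanishes to infinite order
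on $\{x_n=0\}$. Put
$$
v(x)=(u-\tilde\phi)(x_0+x),\qquad
H(r)=\Big(\int_Sv(r\theta)^2\,d\theta\Big)^{1/2}.
$$

\begin{theorem}[Frequency and blowups]\label{thm:known}
The limit $\kappa=\lim_{r\to0}\log H(r)/\log r$ exists and belongs to
$\{0,1,\frac32\}\cup[2,\infty]$. Moreover:
\begin{enumerate}
\item[(i)] $|v|+|x||\nabla v|=o(|x|^\lambda)$ for every $\lambda<\kappa$.
\item[(ii)] If $\kappa<\infty$, then along some sequence $r\to0$ the
functions $v(rx)/H(r)$ converge in $C^1_{\rm loc}(B_1^+\cup B_1')$ to a
nonzero $\kappa$-homogeneous solution with zero obstacle.
\item[(iii)] If $\kappa$ is an even integer, then
$|v-p|+|x||\nabla(v-p)|=o(|x|^\kappa)$ for some $p\in\EE_\kappa$.
\end{enumerate}
\end{theorem}

At free boundary points this is contained in
\cite[Sections 2.3--2.5 and Theorems 2.6.2, 2.6.3]{GP}. Indeed, for each $k$
the function called $u_k$ there differs from $v$ by a smooth function that
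is $O(|x|^{k+1})$, and the pointwise and gradient bounds follow from the
$C^{1,\alpha}$ estimate applied to rescalings. At all other points $v$ is
smooth up to $\{x_n=0\}$, and the theorem follows from Taylor's formula.

\begin{definition}\label{def:mult}
The \emph{multiplicity} $m(x_0)$ of $u$ at $x_0$ is $\kappa-1$ if $\kappa$ is
an odd integer, $\infty$ if $\kappa=\infty$, and $\lfloor\kappa\rfloor$
otherwise. The \emph{degenerate set} is
$$
\Deg(u)=\{x_0\in B_R'\mid\kappa\geq2\}=\{x_0\in B_R'\mid m(x_0)\geq2\}.
$$
\end{definition}

Thus, for an integer $m$, we have $m(x_0)\geq m$ exactly when $\kappa>m$, or
when $\kappa=m$ and $m$ is even.

\section{A Monneau type inequality}\label{sec:monneau}

Fix an integer $m\geq1$. In this section and the next, positive constants
$c$ and $C$ depend only on $n$ and $m$. To a function $w$ on a half-ball we
associate
$$
W(t,\theta)=e^{-mt}w(e^t\theta),
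$$
defined on a part of the cylinder $\Cyl=\R\times S$. We regard the elements
of $\HH_m$ as functions on $\Cyl$ that do not depend on $t$. Let
$\|\cdot\|_s$ and $\dist_s$ denote the norm and the distance in $W^{1,2}$ of
the slab $\Cyl_s=(s-1,s)\times S$. For an interval $I$ put
$$
\D(W;I)=\int_I\Big(\|W_t\|^2_{L^2(S)}
+\dist_{W^{1,2}(S)}(W,\HH_m)^2\Big)\,dt,
$$
and let
$$
[w]^2=\|W\|_0^2+\D(W;(-\infty,0)).
$$
By Poincar\'e's inequality in $t$, $\D(W;(s-1,s))$ is comparable to
$\dist_s(W,\HH_m)^2$. Integrating $W_t$, and using that $\HH_m$ has finite
dimension, we also get
\begin{equation}\label{eq:growth}
\|W\|_\sigma\leq C(1+|\sigma-s|)^{1/2}\big(\|W\|_s+\D(W;I)^{1/2}\big)
\qquad\text{if }\Cyl_s\cup\Cyl_\sigma\subset I\times S.
\end{equation}

\begin{definition}\label{def:order}
We say that $w$ \emph{has order $m$} at the origin if, for some $s_0$,
$$
\int_{-\infty}^{s_0}\dist_s(W,\EE_m)^2\,ds<\infty.
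$$
At other points of $\{x_n=0\}$ the notion is defined by translation.
\end{definition}

The functions of order $m$ form a vector space. By \eqref{eq:growth} they
satisfy $\|W\|_s=O(|s|^{1/2})$. Since $|s|^{-1/2}$ is not square integrable
at $-\infty$, they also satisfy
\begin{equation}\label{eq:N}
\liminf_{s\to-\infty}\ \|W\|_s\,\dist_s(W,\EE_m)=0.
\end{equation}

Fix a smooth nonincreasing function $\chi$ with $\chi(t)=1$ for $t\leq-1$ and
$\chi(t)=0$ for $t\geq-\frac12$. In the next statement, $h$ plays the role
of the Taylor remainder of an obstacle.

\begin{theorem}[Monneau type inequality]\label{thm:monneau}
Let $w\in C^1(\overline{B_1^+})$ be harmonic in $B_1^+$ and satisfy
\eqref{eq:N}. Let $h\in C^1(\overline{B_1'})$ satisfy $h(0)=0$ and
$|\nabla h|\leq b|x'|^m$. If $(w+h)\,\partial_nw\geq0$ in a neighborhood of
the origin in $B_1'$, then
$$
c\,[w]^2\leq-\int_{B_1'}\chi(\log|x|)^2\,
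\frac{(w+h)\,\partial_nw}{|x|^{n-2+2m}}\,dx'
+C\dist_0(W,\OO_m)^2+Cb^2.
$$
\end{theorem}

\begin{corollary}\label{cor:order}
If, in addition, $(w+h)\,\partial_nw\geq0$ on all of $B_1'$, then
\begin{gather}
\|W\|_s\leq C\dist_s(W,\OO_m)+Cbe^s\qquad\text{for all }s\leq0,
\label{eq:notodd}\\
\int_{-\infty}^0\dist_s(W,\EE_m)^2\,ds\leq C\big(\|W\|_0^2+b^2\big).
\label{eq:unif}
\end{gather}
\end{corollary}

\section{The Monneau type inequality: proofs}\label{sec:monneau-proofs}

Put $\mu=m(m+n-2)$ and $\gamma=2m+n-2$. A function $w$ is harmonic exactly
when
$$
\mathcal LW:=W_{tt}+\gamma W_t+\Delta_SW+\mu W=0.
$$
Green's formula for this operator reads
\begin{equation}\label{eq:green}
\begin{aligned}
\mathcal B(W,V):={}&\int_\Cyl\big(W_tV_t-\gamma W_tV
+\nabla_SW\cdot\nabla_SV-\mu WV\big)\\
={}&\int_{\partial\Cyl}V\,\partial_\nu W-\int_\Cyl V\,\mathcal LW.
\end{aligned}
\end{equation}

\subsection{Positivity on the hemisphere}
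The fact that $m$ is an integer enters through the following lemma.

\begin{lemma}\label{lem:symbol}
Let $\omega\in\R$ and $\lambda=m+i\omega$. If
$\Phi\in W^{1,2}(S;\mathbb C)$ solves
$-\Delta_S\Phi=\lambda(\lambda+n-2)\Phi$ in $S$, then
$$
Q_\omega(\Phi):=\int_S|\nabla_S\Phi|^2+(\omega^2-\mu)|\Phi|^2
\geq c\Big(\omega^2\|\Phi\|_{L^2(S)}^2
+\dist_{W^{1,2}(S)}(\Phi,\HH_m\otimes\mathbb C)^2\Big).
$$
\end{lemma}

\begin{proof}
The claim is clear if $\omega^2\geq2\mu$, so assume $\omega^2<2\mu$. Expand
$\Phi$ in spherical harmonics in the variable $\theta'/|\theta'|$. The
expansion is orthogonal for all the forms involved. We may therefore assume
that $\Phi$ is a function of $|\theta'|$ times $P(\theta')$, where $P$ is a
real homogeneous harmonic polynomial of some degree $j$ on $\R^{n-1}$,
normalized in $L^2(\partial S)$.

If $j>m$, the even reflection of $\Phi$ is orthogonal to all spherical
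harmonics of degree at most $m$ on $\partial B_1$. Hence
$\int|\nabla_S\Phi|^2\geq(m+1)(m+n-1)\int|\Phi|^2$, which gives the claim.

Let now $j\leq m$. Since $\Phi$ is regular at the pole, it is a multiple of
$$
\Phi_{\lambda,P}(\theta)=P(\theta')\,
{}_2F_1\big(\alpha,\beta;j+\tfrac{n-1}2;|\theta'|^2\big),\qquad
\alpha=\frac{j-\lambda}2,\quad\beta=\frac{j+\lambda+n-2}2.
$$
This is an entire function of $\lambda$ with values in $C^1(\overline S)$.
The function $\Phi_{m,P}$ belongs to $\EE_m$ if $m-j$ is even and to $\OO_m$
if $m-j$ is odd, and these functions span $\HH_m$. The right-hand side of
the claim is thus at most $C\omega^2$ for $\Phi=\Phi_{\lambda,P}$. It remains
to prove $Q_\omega(\Phi_{\lambda,P})\geq c\,\omega^2$, and by conjugation and
continuity we may take $\omega>0$.

The third parameter of ${}_2F_1$ equals $\alpha+\beta+\frac12$. Gauss'
connection formula therefore gives $\Phi_{\lambda,P}=fP$ and
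$\partial_\nu\Phi_{\lambda,P}=gP$ on $\partial S$, where
$$
f=\frac{\sqrt\pi\,\Gamma(j+\frac{n-1}2)}
{\Gamma(\alpha+\frac12)\Gamma(\beta+\frac12)},\qquad
g=\frac{2\sqrt\pi\,\Gamma(j+\frac{n-1}2)}{\Gamma(\alpha)\Gamma(\beta)}.
$$
Since $\Re\big(\lambda(\lambda+n-2)\big)=\mu-\omega^2$, integration by parts
yields $Q_\omega(\Phi_{\lambda,P})=\Re(g\bar f)$.

Let $G(\zeta)=\Gamma(\zeta+\frac12)/\Gamma(\zeta)$, so that
$g/f=2G(\alpha)G(\beta)$. By the reflection formula,
$G(\alpha)=\tan(\pi\alpha)\,G(\frac12-\alpha)$. As $m-j$ is an integer,
$$
\tan(\pi\alpha)=-i\tau,\qquad
\tau=\begin{cases}\tanh(\pi\omega/2)&\text{if $m-j$ is even},\\
\coth(\pi\omega/2)&\text{if $m-j$ is odd}.\end{cases}
$$
Consequently
$$
Q_\omega(\Phi_{\lambda,P})
=2\tau|f|^2\cdot\Im\big(G(\tfrac12-\alpha)\,G(\beta)\big).
$$
We show that each of the two factors is at least $c\,\omega$.

The first factor is positive for $\omega>0$. At $\omega=0$, the number $f$ is
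nonzero if $m-j$ is even and has a simple zero if $m-j$ is odd. In both
cases $\tau|f|^2\geq c\,\omega$.

For the second factor, note that $\frac12-\alpha$ and $\beta$ have positive
real part and imaginary part $\omega/2$. For such $\zeta$, the product
formula for $\Gamma$ gives
$$
\arg G(\zeta)=\sum_{k\geq0}\big(\arg(\zeta+k)-\arg(\zeta+k+\tfrac12)\big)
\in(0,\arg\zeta)\subset(0,\tfrac\pi2).
$$
Hence the second factor is positive for $\omega>0$. Its derivative at
$\omega=0$ is also positive, because $G>0$ and $G'>0$ on $(0,\infty)$. This
completes the proof.
\end{proof}

\subsection{Positivity on the cylinder}

\begin{lemma}\label{lem:cyl}
Let $U\in C^1(\overline\Cyl)$ be equal to $p\in\EE_m$ near $t=-\infty$ and to
$q\in\OO_m$ near $t=+\infty$. Suppose that $-\mathcal LU=F_1+F_2$, where
$F_i\in L^2$ vanishes outside the slab $\Cyl_{s_i}$. Then
$$
c\big(\D(U;\R)+|p|^2+|q|^2\big)\leq\int_{\partial\Cyl}U\,\partial_\nu U
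+C\sum_i\|F_i\|_{L^2}\big(\|F_i\|_{L^2}+\|U\|_{s_i}\big).
$$
\end{lemma}

\begin{proof}
\emph{Step 1: The Robin problem.} We claim that for $F\in L^2(\Cyl)$ there is
a unique $Z\in W^{1,2}(\Cyl)$ such that
\begin{equation}\label{eq:robin}
\mathcal B(Z,V)+\int_{\partial\Cyl}ZV=\int_\Cyl FV
\qquad\text{for all }V\in W^{1,2}(\Cyl).
\end{equation}
The Fourier transform in $t$ turns the left-hand side into a family of forms
on $W^{1,2}(S;\mathbb C)$, with real part
$Q_\omega(\Phi)+\int_{\partial S}|\Phi|^2$ on the diagonal. For
$\omega^2\geq2\mu$ they are uniformly coercive with respect to
$\|\nabla_S\Phi\|^2_{L^2}+(1+\omega^2)\|\Phi\|^2_{L^2}$. For every $\omega$
they are Fredholm of index zero. By Lemma~\ref{lem:symbol}, an element of
the kernel vanishes on $\partial S$. Its conormal derivative then vanishes
as well, so it is zero. By continuity in $\omega$ the inverses are uniformly
bounded. Thus the form in \eqref{eq:robin} defines an isomorphism from
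$W^{1,2}(\Cyl)$ onto its dual.

Conjugation by $\exp(\delta\min\{|t-s|,T\})$ changes this isomorphism by
$O(\delta)$, uniformly in $s$ and $T$. Hence, for a small fixed $\delta>0$,
\begin{equation}\label{eq:decay}
\|Z\|_\sigma\leq Ce^{-\delta|\sigma-s|}\|F\|_{L^2}
\qquad\text{if $F$ vanishes outside }\Cyl_s.
\end{equation}

\smallskip
\emph{Step 2: Decaying functions.} We prove the inequality, without the
terms $|p|^2$ and $|q|^2$, when $U\in C^1(\overline\Cyl)\cap W^{1,2}(\Cyl)$ and
$\partial_\nu U\in L^2(\partial\Cyl)$. We allow $F=-\mathcal LU$ to be a sum
of four terms $F_i$ as in the statement.

Let $Z$ solve \eqref{eq:robin} and put $U_0=U-Z$, so that $\mathcal LU_0=0$.
By Plancherel's theorem and Lemma~\ref{lem:symbol},
\begin{align*}
c\,\D(U_0;\R)&\leq\mathcal B(U_0,U_0)
=\int_{\partial\Cyl}(\partial_\nu U+Z)(U-Z)\\
&\leq\int_{\partial\Cyl}U\,\partial_\nu U-\mathcal B(U,Z)+\int_\Cyl FZ
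+\int_{\partial\Cyl}UZ.
\end{align*}
Sum the last three terms over slabs. By \eqref{eq:decay}, \eqref{eq:growth}
and the trace inequality, they are bounded by
$$
C\sum_i\|F_i\|_{L^2}\big(\|F_i\|_{L^2}+\|U\|_{s_i}+\D(U;\R)^{1/2}\big).
$$
Since $\D(U;\R)\leq2\D(U_0;\R)+C\|F\|^2_{L^2}$, Young's inequality concludes
this step.

\smallskip
\emph{Step 3: The two ends.} Write $p$ and $q$ as linear combinations of the
functions $\Phi_{m,P}$, and let $p_\lambda$ and $q_\lambda$ be the same
combinations of the $\Phi_{\lambda,P}$. For real $\lambda$, Green's identity
on $S$ gives
$$
(\lambda-m)(\lambda+m+n-2)\int_Sp_\lambda\,p
=\int_{\partial S}\big(p_\lambda\,\partial_\nu p-p\,\partial_\nu p_\lambda\big),
$$
and likewise for $q$. On $\partial S$ we have $\partial_\nu p=0$ and $q=0$.
It follows that, as $\epsilon\to0$,
\begin{equation}\label{eq:ends}
\begin{aligned}
\int_{\partial S}p_{m+\epsilon}\,\partial_\nu p_{m+\epsilon}
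&=-\gamma\epsilon|p|^2+O(\epsilon^2),\\
\int_{\partial S}q_{m-\epsilon}\,\partial_\nu q_{m-\epsilon}
&=-\gamma\epsilon|q|^2+O(\epsilon^2).
\end{aligned}
\end{equation}
Choose $T$ such that $U=p$ for $t\leq-T$ and $U=q$ for $t\geq T$. For
$\epsilon>0$ put
$$
U^\epsilon=U+\chi(t+T)\big(e^{\epsilon t}p_{m+\epsilon}-p\big)
+\chi(T-t)\big(e^{-\epsilon t}q_{m-\epsilon}-q\big).
$$
This function decays exponentially at both ends, and tends to $U$ locally in
$C^1$. The difference $\mathcal LU^\epsilon-\mathcal LU$ is supported in two
fixed slabs and tends to zero in $L^2$. Integrating \eqref{eq:ends} against
$e^{-2\epsilon|t|}$, we find
$$
\int_{\partial\Cyl}U^\epsilon\,\partial_\nu U^\epsilon\ \longrightarrow\
\int_{\partial\Cyl}U\,\partial_\nu U-\frac\gamma2\big(|p|^2+|q|^2\big).
$$
Apply Step 2 to $U^\epsilon$ and use Fatou's lemma for $\D$.
\end{proof}

\subsection{Localization}

\begin{proof}[Proof of Theorem~\ref{thm:monneau}]
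Write $\epsilon_s=\dist_s(W,\EE_m)$ and $\delta=\dist_0(W,\OO_m)$. We let
$s\to-\infty$ along a decreasing sequence on which $\epsilon_s\|W\|_s\to0$.
Then also $\epsilon_s\to0$, since $\epsilon_s\leq\|W\|_s$. Let $p\in\EE_m$ and
$q\in\OO_m$ realize the distances $\epsilon_s$ and $\delta$. Put
$\chi_s(t)=1-\chi(t-s)$ and
$$
U=\chi\chi_sW+(1-\chi_s)p+(1-\chi)q.
$$
Lemma~\ref{lem:cyl} applies with $s_1=s$ and $s_2=0$, and
$$
\|F_1\|_{L^2}\leq C\epsilon_s,\quad\|F_2\|_{L^2}\leq C\delta,\quad
\|U\|_s\leq C\|W\|_s,\quad\|U\|_0\leq C(|q|+\delta).
$$
On $\partial\Cyl$ we have
$$
U\,\partial_\nu U=\chi^2\chi_s^2\,W\partial_\nu W
+\chi_s(1-\chi_s)\,p\,\partial_\nu(W-p)+\chi(1-\chi)(W-q)\,\partial_\nu q.
$$
By \eqref{eq:green}, the integral of the second term equals
$\mathcal B(W-p,\chi_s(1-\chi_s)p)$, which is $O(\epsilon_s\|W\|_s)$. The
integral of the third term is at most $C\delta|q|$.

Let $X_s^2=\|W\|_0^2+\D(W;(s,0))$. Since $U=W$ for $s<t<-1$, we have
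$X_s^2\leq C(\D(U;\R)+|q|^2+\delta^2)$. The lemma and Young's inequality now
give
\begin{equation}\label{eq:trunc}
cX_s^2\leq\int_{\partial\Cyl}\chi^2\chi_s^2\,W\partial_\nu W+C\delta^2+o(1).
\end{equation}

The function $\hat h(t,\theta)=e^{-mt}h(e^t\theta')$ satisfies
$\|\hat h\|_\sigma\leq Cbe^\sigma$. By \eqref{eq:green} and \eqref{eq:growth},
$$
\Big|\int_{\partial\Cyl}\chi^2\chi_s^2\,\hat h\,\partial_\nu W\Big|
=\big|\mathcal B(W,\chi^2\chi_s^2\hat h)\big|\leq Cb\,(X_s+\epsilon_s).
$$
We may therefore replace $W\partial_\nu W$ by $(W+\hat h)\partial_\nu W$ in
\eqref{eq:trunc}, at the cost of decreasing $c$ and adding $Cb^2$ on the
right. The new integrand is nonpositive near $t=-\infty$, so we can let
$s\to-\infty$ by monotone convergence. Since
$\partial_\nu W=-|x|^{1-m}\partial_nw$ and $dt\,d\theta=|x|^{1-n}dx'$ on
$\partial\Cyl$, the result is the stated inequality.
\end{proof}

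\begin{proof}[Proof of Corollary~\ref{cor:order}]
The integral term in Theorem~\ref{thm:monneau} can now be dropped. This
gives $[w]\leq C(\|W\|_0+b)$. The same argument for $e^{-ms}w(e^sx)$ and
$e^{-ms}h(e^sx')$ gives \eqref{eq:notodd}. To obtain \eqref{eq:unif} it is
thus enough to show that, for $s\leq0$,
\begin{equation}\label{eq:pure}
\dist_s(W,\EE_m)\leq C\delta,\qquad\text{where }
\delta=\dist_s(W,\HH_m)+be^s.
\end{equation}
We may assume $\delta\leq\|W\|_s$. Choose $p\in\EE_m$ and $q\in\OO_m$ with
$\|W-p-q\|_s\leq\delta$. We claim that
\begin{equation}\label{eq:pq}
|p|\,|q|\leq C\delta\|W\|_s.
\end{equation}

Suppose that $p$ and $q$ are nonzero. Then
$P(x')=-p(x',0)\,\partial_nq(x',0)$ is a nonzero homogeneous polynomial of
odd degree $2m-1$. By compactness, $\max_{\partial S}|P|\geq c|p||q|$. Fix a
nonzero function $\zeta_0\geq0$ in $C_c^\infty(-1,0)$ and put
$$
\zeta(t,\theta)=\zeta_0(t-s)\Big(1+\frac{P(\theta')}{\max_{\partial S}|P|}\Big)
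\geq0.
$$
Since $\int_{\partial S}P=0$, formula \eqref{eq:green} gives
$$
\mathcal B\big(p+q,\zeta(p+q)\big)=\int_{\partial\Cyl}\zeta P\geq c|p||q|.
$$
On the other hand, $\mathcal B(W,\zeta(W+\hat h))\leq0$ by the sign
assumption. The two left-hand sides differ by at most $C\delta\|W\|_s$, and
\eqref{eq:pq} follows.

By \eqref{eq:notodd}, $\|W\|_s\leq C(|p|+\delta)$. If $|p|\leq\delta$, this
already gives \eqref{eq:pure}. Otherwise $\|W\|_s\leq C|p|$, and
\eqref{eq:pq} yields $|q|\leq C\delta$, which again gives \eqref{eq:pure}.
\end{proof}

\section{Multiplicity and order}\label{sec:mult}

\begin{proposition}\label{prop:mult}
Let $x_0\in B_R'$ and $m\geq1$. Then $u_\phi$ has multiplicity at least $m$
at $x_0$ if and only if $u_\phi-T^m_{x_0}\phi$ has order $m$ at $x_0$.
\end{proposition}

\begin{proof}
Translate and rescale so that a small ball about $x_0$ becomes $B_1$. Let
$w=u_\phi-T^m_0\phi$, and let $h=T_0^m\phi-\phi$ on $B_1'$. Then
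$(w+h)\,\partial_nw=0$ on $B_1'$. Moreover, $w$ differs from the function $v$
of Theorem~\ref{thm:known} by a smooth function that is $O(|x|^{m+1})$.

Suppose that the multiplicity is at least $m$. By part (i) or (iii) of that
theorem, $\|W-p\|_s\to0$ as $s\to-\infty$ for some $p\in\EE_m$. So
\eqref{eq:N} holds, and $w$ has order $m$ by \eqref{eq:unif}.

Conversely, let $w$ have order $m$. Then $\|W\|_s=O(|s|^{1/2})$, so
$\kappa\geq m$. It remains to exclude that $\kappa=m$ is odd. In that case
let $v_0$ be the blowup given by (ii), along radii $r_j\to0$. Take
$q\in\OO_m$ with $\partial_nq(x',0)=|x'|^{m-1}$. Green's identity on $S$ for
$v_0$ and $q$ gives $\int_{\partial S}v_0=0$. As $v_0\geq0$ on $\partial S$, it
vanishes there, and so $v_0\in\OO_m$ by odd reflection. Along
$s_j=\log r_j-1$ we therefore have
$$
\dist_{s_j}(W,\OO_m)=o(\|W\|_{s_j}),\qquad\|W\|_{s_j}\geq e^{s_j/2}
$$
for large $j$, where the lower bound comes from $\kappa=m$. This contradicts
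\eqref{eq:notodd}.
\end{proof}

\part{Several Points}\label{part:several}

\section{Degenerate set: statement of main results}\label{sec:main}

\begin{definition}
For an integer $m\geq2$ let
$$
\cod(m)=\binom{m+n-2}{n-1}-(n-1),
$$
and let $\cod(\infty)=\infty$. The \emph{codimension} of a solution $u$ is
$$
\Cod(u)=\sum_{x\in\Deg(u)}\cod(m(x)).
$$
\end{definition}

The binomial coefficient is the dimension of the space of polynomials of
degree less than $m$ on $\R^{n-1}$. The function $\cod$ is strictly
increasing, with $\cod(2)=1$ and $\cod(3)=1+\frac12n(n-1)$.

Fix any $\epsilon>0$. The words \emph{almost every $\psi$} refer to the random
entire function
$$
\psi(x')=\sum_\alpha\xi_\alpha\frac{(x')^\alpha}{|\alpha|!},
$$
where the $\xi_\alpha$ are independent and uniformly distributed in
$[-\epsilon,\epsilon]$.

\begin{theorem}[Finiteness of the degenerate set]\label{thm:finite}
Let $k\geq0$. Let $\phi_t\in C^\infty(K)$, $t\in[0,1]^k$, be a family that is
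Lipschitz in $t$ with respect to each $C^j(K)$ norm. Then, for almost every
$\psi$,
$$
\Cod(u_{\phi_t+\psi})\leq k\qquad\text{for all }t\in[0,1]^k.
$$
Moreover, for $j=1,\dots,k$, the set of $t$ with
$\Cod(u_{\phi_t+\psi})\geq j$ has $\sigma$-finite $\Hau^{k-j}$ measure.
\end{theorem}

In particular, every free boundary in the perturbed family is a smooth
manifold in $B_R'$ outside at most $k$ points. If $k\leq\frac12n(n-1)$, the
only degenerate frequencies that can occur are $2$ and $3$. By
Remark~\ref{rem:data}, one may keep the obstacle fixed, for instance equal
to zero, and perturb only the boundary values.

\begin{theorem}[Optimality]\label{thm:sharp}
Let $m_1,\dots,m_\ell\geq2$ be integers, $k=\sum_i\cod(m_i)$ and
$M=1+\max_im_i$. There exist $\delta>0$ and an affine family of entire
obstacles $\phi_t$, $t\in[0,1]^k$, with the following property. If
$\hat\phi_t\in C^\infty(K)$ is continuous in $t$ with respect to the $C^M$
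norm and $\sup_t\|\hat\phi_t-\phi_t\|_{C^M}<\delta$, then some
$u_{\hat\phi_t}$ has multiplicities at least $m_1,\dots,m_\ell$ at $\ell$
distinct points.
\end{theorem}

Combining the two theorems, for small $\epsilon$ and almost every $\psi$ some
$u_{\phi_t+\psi}$ has exactly $\ell$ degenerate points, of multiplicities
exactly $m_1,\dots,m_\ell$.

\begin{theorem}[Prescribed singularities]\label{thm:prescribe}
Let $x_1,\dots,x_\ell\in B_1'$ be distinct and let $N\geq1$ be an integer. For
each $i$ let $v_i$ be a solution with zero obstacle in a half-ball centered
at $x_i$. Then there is a solution $u$ with zero obstacle in $B_1^+$ such
that
$$
u(x)=v_i(x)+O(|x-x_i|^N)\qquad\text{as }x\to x_i,\quad i=1,\dots,\ell,
$$
and $u$ has no degenerate points in $B_1'\setminus\{x_1,\dots,x_\ell\}$.
\end{theorem}

For the last statement, and throughout Sections~\ref{sec:stab} and
\ref{sec:interp}, we fix integers $m_1,\dots,m_\ell\geq1$ and a configuration
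$\bx^0=(x_1^0,\dots,x^0_\ell)$ of distinct points of $B_R'$. We put
$$
D=\sum_i\binom{m_i+n-2}{n-1},\qquad M=1+\max_im_i.
$$

\begin{theorem}[Hermite interpolation]\label{thm:hermite}
There exist a $D$-dimensional space $Y$ of polynomials on $\R^{n-1}$ and a
neighborhood $\U$ of $\bx^0$ in $(B_R')^\ell$ with the following property.
For every $\phi\in C^\infty(K)$ and $\bx\in\U$ there is exactly one
$y=y(\phi,\bx)\in Y$ such that $u_{\phi+y}$ has multiplicity at least $m_i$ at
$x_i$ for all $i$. Moreover, for any fixed norm on $Y$,
\begin{equation}\label{eq:lip}
\|y(\phi,\bx)-y(\hat\phi,\hat\bx)\|\leq C\|\phi-\hat\phi\|_{C^M}
+C|\bx-\hat\bx|\,\|\hat\phi\|_{C^{M+1}},
\end{equation}
with $C$ independent of the obstacles and of $\bx,\hat\bx\in\U$.
\end{theorem}

\section{A stability estimate}\label{sec:stab}

Choose $r_0>0$ such that the balls $B_{4r_0}(x_i^0)$ are disjoint and
contained in $B_R$. We only consider configurations $\bx$ with
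$|\bx-\bx^0|$ small compared with $r_0$. Constants may now depend on $R$,
$r_0$, $\bx^0$ and the $m_i$. For $f\in C^\infty(K)$, let $J_\bx f\in\R^D$ be
the list of the derivatives of $f$ of order less than $m_i$ at $x_i$,
$i=1,\dots,\ell$.

The next definition collects the properties of a difference of two
solutions that we need. Here $f$ stands for the difference of the obstacles
and $E$ for an error in the equation.

\begin{definition}\label{def:triple}
Let $z\in\V$, $f\in C^\infty(K)$ and $E\in\V^*$, and put
$L=\langle z,\cdot\rangle+E$. The triple $(z,f,E)$ is \emph{admissible at
$\bx$} if the following conditions hold, the last two for every $i$.
\begin{enumerate}
\item[(a)] $L(\zeta)$ depends only on the trace of $\zeta$ on $K$, and
$L(z-f)\leq0$.
\item[(b)] $E$ vanishes on functions supported in $B_{r_0}(x_i)$. The
function $z$ is harmonic in $B^+_{r_0}(x_i)$ and $C^1$ on its closure, and
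$(z-f)\,\partial_nz\geq0$ on $B'_{r_0}(x_i)$.
\item[(c)] $w_i:=z-T^{m_i}_{x_i}f$ has order $m_i$ at $x_i$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:stab}
There exist a $D$-dimensional space $Y$ of polynomials, a neighborhood $\U$
of $\bx^0$ and a constant $C$ such that the following holds for all
$\bx\in\U$. The map $J_\bx\colon Y\to\R^D$ is an isomorphism, and every triple
$(z,y+e,E)$ that is admissible at $\bx$, with $y\in Y$, satisfies
\begin{equation}\label{eq:stab}
\|y\|+\|z\|\leq C\big(\|e\|_{C^M}+\|E\|\big).
\end{equation}
\end{proposition}

\begin{proof}
In the first three steps $\bx=\bx^0$ and $J=J_{\bx^0}$. We define $[w_i]$ as
in Section~\ref{sec:monneau}, with $m=m_i$, after rescaling $B_{r_0}(x_i)$ to
$B_1$. By (c), the quantity
$$
X^2=\|z\|^2+\sum_i[w_i]^2
$$
is finite. Fix a linear right inverse $a\mapsto g_a\in C^\infty(K)$ of $J$.

\smallskip
\emph{Step 1: Summing the weights.} Consider an admissible triple with
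$$
f=f_0+f_1,\qquad f_0=g_a+e,
$$
where $f_1$ vanishes near each $x_i$. Put $\delta=\|e\|_{C^M}+\|E\|$ and
$$
\rho_i(x)=\chi\Big(\log\frac{|x-x_i|}{r_0}\Big)^2|x-x_i|^{2-n-2m_i}.
$$
Theorem~\ref{thm:monneau} applies to $w_i$ with $h=T^{m_i}_{x_i}f_0-f_0$,
because $w_i+h=z-f_0$ coincides with $z-f$ near $x_i$. It gives
$$
c\,[w_i]^2\leq-\int_K\rho_i\,(z-f_0)\,\partial_nz+C\|z\|^2+C(|a|+\delta)^2.
$$
By (b), the first term on the right is at most
$-\int_K\rho_if_1\,\partial_nz=L(\rho_if_1)$. Similarly, (a) gives
$$
\tfrac12\|z\|^2\leq L(z-f_0)+C(|a|+\delta)^2\leq L(f_1)+C(|a|+\delta)^2.
$$
Multiply the last inequality by a large constant $A$ and add the previous
ones. With $\rho=A+\sum_i\rho_i$ we obtain
\begin{equation}\label{eq:garding}
c_0X^2\leq L(\rho f_1)+C_0\big(|a|^2+\delta^2\big).
\end{equation}
The constants $A$, $c_0$ and $C_0$ do not depend on $f_1$.

\smallskip
\emph{Step 2: Reading the jets from $z$.} We claim that for every $\eta>0$
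there are $\zeta_1,\dots,\zeta_D\in\V\cap C^\infty(\overline{B_1^+})$,
vanishing near each $x_i$, such that all admissible triples satisfy
\begin{equation}\label{eq:jets}
\big|Jf-(\langle z,\zeta_j\rangle)_{j=1}^D\big|\leq\eta X.
\end{equation}
Let $P\in\EE_k$ with $k<m_i$, and let $P_k$ be the homogeneous part of degree
$k$ of $(T^{m_i}_{x_i}f)(x_i+\cdot)$. Even spherical harmonics of different
degrees are orthogonal on $S$. Hence \eqref{eq:growth} gives, for small $r$,
$$
\Big|r^{-k}\int_Sz(x_i+r\theta)P(\theta)\,d\theta-\int_SP_kP\Big|
\leq Cr|\log r|^{1/2}\,[w_i]\,|P|.
$$
The components of $Jf$ are fixed linear combinations of such numbers
$\int_SP_kP$. For fixed $r$, the first integral is a bounded linear
functional of $z\in\V$. Choosing $r$ small and using Riesz' theorem, we get
\eqref{eq:jets} with $\eta/2$ in place of $\eta$ and some $\zeta_j\in\V$. The
claim follows, since smooth functions vanishing near finitely many given
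points are dense in $\V$.

\smallskip
\emph{Step 3: The choice of $Y$.} For $a\in\R^D$ define
$$
y_a=g_a-\frac{C_0+2}\rho\sum_ja_j\zeta_j\ \in C^\infty(K).
$$
Then $Jy_a=a$. Let $(z,y_a+e,E)$ be admissible, and take $f_1=y_a-g_a$ in
Step 1. Since $Jf=a+Je$, we deduce from \eqref{eq:jets} that
$$
L(\rho f_1)=-(C_0+2)\sum_ja_jL(\zeta_j)
\leq-(C_0+2)|a|^2+(C_0+2)\,\eta|a|X+C_\eta|a|\delta.
$$
Fix $\eta$ so small that the middle term is at most
$|a|^2+\frac12c_0X^2$. Then \eqref{eq:garding} becomes
$$
\tfrac12c_0X^2+|a|^2\leq C_0\delta^2+C_\eta|a|\delta.
$$
This proves \eqref{eq:stab} at $\bx^0$ for the space $\{y_a\mid a\in\R^D\}$.

Now replace a basis of this space by polynomials close to it in $C^M(K)$,
and let $Y$ be their span. The resulting change in $y_a$ is an arbitrarily
small multiple of $|a|$. It can be included in $e$ and absorbed in the
left-hand side of \eqref{eq:stab}. The map $J$ remains an isomorphism.

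\smallskip
\emph{Step 4: Moving the points.} Let $\vartheta\in C_c^\infty(B_{3r_0})$ be
radial and nonnegative, with $\vartheta=1$ on $B_{2r_0}$. For $\bx$ and
$\hat\bx$ near $\bx^0$ put
$$
\Theta(x)=x+\sum_i\vartheta(x-x_i)\,(\hat x_i-x_i).
$$
This diffeomorphism preserves $B_1^+$ and $K$. On $B_{2r_0}(x_i)$ it is the
translation that takes $x_i$ to $\hat x_i$. We have
\begin{equation}\label{eq:theta}
\begin{aligned}
|\langle z\circ\Theta,\zeta\circ\Theta\rangle-\langle z,\zeta\rangle|
&\leq C|\bx-\hat\bx|\,\|z\|\,\|\zeta\|,\\
\|f\circ\Theta-f\|_{C^M}&\leq C|\bx-\hat\bx|\,\|f\|_{C^{M+1}},
\end{aligned}
\end{equation}
and the first difference is zero if $\zeta\circ\Theta$ is supported in some
$B_{r_0}(x_i)$.

Take $\bx=\bx^0$, and let $(z,y+e,E)$ be admissible at $\hat\bx$. Compose $z$
and $y+e$ with $\Theta$, and replace $L$ by
$\zeta\mapsto L(\zeta\circ\Theta^{-1})$. We obtain a triple
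$(z\circ\Theta,y+\hat e,\hat E)$ that is admissible at $\bx^0$, with
$$
\|\hat e\|_{C^M}+\|\hat E\|\leq C\big(\|e\|_{C^M}+\|E\|\big)
+C|\bx^0-\hat\bx|\big(\|y\|+\|z\|\big).
$$
If $\U$ is small enough, the last term is absorbed in \eqref{eq:stab}, and
$J_{\hat\bx}$ is an isomorphism on $Y$ by continuity.
\end{proof}

\begin{lemma}\label{lem:lip}
Let $\bx,\hat\bx\in\U$, and let $f=\phi+y$ and $\hat f=\hat\phi+\hat y$, where
$y,\hat y\in Y$. Suppose that, for every $i$, the function
$$
\big(u_f-T^{m_i}_{x_i}f\big)(x_i+\cdot)
-\big(u_{\hat f}-T^{m_i}_{\hat x_i}\hat f\big)(\hat x_i+\cdot)
$$
has order $m_i$ at the origin. Then
$$
\|y-\hat y\|\leq C\|\phi-\hat\phi\|_{C^M}
+C|\bx-\hat\bx|\,\|\hat f\|_{C^{M+1}}.
$$
\end{lemma}

\begin{proof}
With $\Theta$ as in Step 4, put
$$
z=u_f-u_{\hat f}\circ\Theta,\qquad
L(\zeta)=\langle u_f,\zeta\rangle
-\langle u_{\hat f},\zeta\circ\Theta^{-1}\rangle,\qquad
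E=L-\langle z,\cdot\rangle.
$$
The triple $(z,f-\hat f\circ\Theta,E)$ is admissible at $\bx$. Indeed, by
\eqref{eq:vi},
$$
L(z-f+\hat f\circ\Theta)
=-\langle u_f,(u_{\hat f}-\hat f)\circ\Theta\rangle
-\langle u_{\hat f},(u_f-f)\circ\Theta^{-1}\rangle\leq0.
$$
The sign in (b) follows in the same way from the pointwise boundary
conditions, and (c) is the hypothesis. By \eqref{eq:theta} and
\eqref{eq:vi}, $\|E\|\leq C|\bx-\hat\bx|\,\|\hat f\|_{C^1}$. It remains to
apply \eqref{eq:stab} with $e=\phi-\hat\phi+\hat f-\hat f\circ\Theta$.
\end{proof}

\section{Interpolation}\label{sec:interp}

We prove existence in a form that also covers Theorem~\ref{thm:prescribe}.

\begin{proposition}\label{prop:exist}
Let $\bx\in\U$, and let $v_i$ be a solution with zero obstacle in
$B^+_{3r_0}(x_i)$, $i=1,\dots,\ell$. For every $\phi\in C^\infty(K)$ there is
exactly one $y\in Y$ such that $f=\phi+y$ satisfies
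\begin{equation}\label{eq:match}
u_f-T^{m_i}_{x_i}f-v_i\ \text{ has order $m_i$ at $x_i$},
\qquad i=1,\dots,\ell.
\end{equation}
\end{proposition}

\begin{proof}
Uniqueness follows from Lemma~\ref{lem:lip}. For existence we use a degree
argument for a penalized problem, whose solutions have ordinary Taylor
expansions.

\smallskip
\emph{Step 1: Penalization.} Let $V=\sum_i\vartheta(\cdot-x_i)\,v_i$ and
$F=-\Delta V$ in $B_1^+$. The function $F$ is bounded and vanishes in each
$B^+_{2r_0}(x_i)$. Since $\vartheta$ is radial and nonnegative, $V$ satisfies
the Signorini boundary conditions with zero obstacle. Hence $V$ minimizes
$\frac12\|\zeta\|^2-\int F\zeta$ among the $\zeta\in\V$ with $\zeta\geq0$ on
$K$.

Let $\beta$ be a smooth, Lipschitz, nonincreasing function that is positive
on $(-\infty,0)$ and zero on $[0,\infty)$. For $\tau\geq0$ and $f=\phi+y$,
define $u^\tau,V^\tau\in\V$ by requiring, for all $\zeta\in\V$,
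$$
\langle u^\tau,\zeta\rangle=\tau\int_K\beta(u^\tau-f)\,\zeta,\qquad
\langle V^\tau,\zeta\rangle=\tau\int_K\beta(V^\tau)\,\zeta+\int_{B_1^+}F\zeta.
$$
These are the Euler--Lagrange equations of strictly convex functionals. By
regularity for the Neumann problem, $u^\tau$ and $V^\tau$ are smooth on the
closure of each $B^+_{r_0}(x_i)$, and they depend continuously on $(\tau,y)$
in every $C^j$ norm there. Thus
$$
\Psi_\tau(y)=J_\bx(u^\tau-V^\tau-\phi-y)
$$
defines a continuous family of maps $Y\to\R^D$. The map $\Psi_0$ is an affine
isomorphism, because $u^0=0$ and $V^0$ does not depend on $y$.

\smallskip
\emph{Step 2: A bound on the zeros.} Suppose that $\Psi_\tau(y)=0$. Put
$z=u^\tau-V^\tau$ and $E(\zeta)=\int F\zeta$. We claim that $(z,f,E)$ is
admissible at $\bx$. We have
$$
L(\zeta)=\tau\int_K\big(\beta(u^\tau-f)-\beta(V^\tau)\big)\,\zeta,
$$
so (a) and (b) follow from the monotonicity of $\beta$.

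To verify (c), note that $z-f=O(|x-x_i|^{m_i})$ on $K$. Since $\beta$ is
Lipschitz, also $\partial_nz=O(|x-x_i|^{m_i})$ on $K$. The same bounds then
hold for $w_i$ and $\partial_nw_i$. The homogeneous terms of the Taylor
series of $w_i$ at $x_i$ are harmonic, and so are determined by their Cauchy
data on $\{x_n=0\}$. Hence the terms of degree less than $m_i$ vanish, and
the term of degree $m_i$ belongs to $\EE_{m_i}$. This proves the claim.

By \eqref{eq:stab},
$$
\|y\|+\|z\|\leq C\big(\|\phi\|_{C^M}+\|F\|_{L^2}\big),
$$
with $C$ independent of $\tau$. By homotopy invariance, $\Psi_\tau$ has degree
$\pm1$ on a large fixed ball of $Y$. It therefore has a zero $y_\tau$ in that
ball for every $\tau$.

\smallskip
\emph{Step 3: The limit.} Let $\tau\to\infty$ along a sequence on which
$y_\tau\to y$. The penalized minimizers converge weakly in $\V$ to the
constrained ones, that is, $u^\tau\rightharpoonup u_{\phi+y}$ and
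$V^\tau\rightharpoonup V$. To see this, compare their energies with those of
$u_{\phi+y_\tau}$ and $V$, and use lower semicontinuity together with the
continuity of $f\mapsto u_f$ from $C^1(K)$ to $\V$.

Corollary~\ref{cor:order} applies to the functions $w_i$ of Step 2, with
$h=T^{m_i}_{x_i}f-f$. It bounds the integral in \eqref{eq:unif}
independently of $\tau$. That integral is lower semicontinuous under weak
convergence, by convexity and Fatou's lemma. Since $V=v_i$ near $x_i$, we
obtain \eqref{eq:match}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hermite}]
Existence and uniqueness follow from Proposition~\ref{prop:mult} and
Proposition~\ref{prop:exist} with all $v_i=0$. Lemma~\ref{lem:lip} with
$\hat\phi=\hat y=0$ gives $\|y(\phi,\bx)\|\leq C\|\phi\|_{C^M}$ for all $\phi$
and $\bx$. With this bound, a second application of the lemma gives
\eqref{eq:lip}.
\end{proof}

By uniqueness, we also have
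\begin{equation}\label{eq:equiv}
y(\phi+y_1,\bx)=y(\phi,\bx)-y_1\qquad\text{for all }y_1\in Y.
\end{equation}

\section{Degenerate set: proofs}\label{sec:proofs}

We give the set of coefficient sequences $\xi=(\xi_\alpha)$ the product
topology. It is compact, and $\psi$ depends continuously on $\xi$ in every
$C^j(K)$. Below, $\PP$ denotes the space of all polynomials on $\R^{n-1}$ up
to some degree. We then split $\psi=P+\psi^*$, where $P\in\PP$ and $\psi^*$
consists of the terms of higher degree. The two parts are independent, and
$P$ is uniformly distributed in a box in $\PP$.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Fix $\ell\geq1$ and integers $m_1,\dots,m_\ell\geq2$, and put
$$
d=\sum_i\cod(m_i)=D-\ell(n-1).
$$
The configurations of $\ell$ distinct points of $B_R'$ are covered by
countably many compact sets $\mathcal K$, each contained in a neighborhood
$\U$ given by Theorem~\ref{thm:hermite}. Fix one of them, with its space
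$Y$. Let $Z$ be the set of pairs $(t,\xi)$ such that, for some
$\bx\in\mathcal K$, the solution $u_{\phi_t+\psi}$ has multiplicity at least
$m_i$ at $x_i$ for all $i$. This means that $y(\phi_t+\psi,\bx)=0$, so $Z$ is
compact.

Choose $\PP\supset Y$, write $\PP=Y\oplus Y^\perp$, and fix $\psi^*$. By
\eqref{eq:equiv}, the corresponding slice of $Z$ in $[0,1]^k\times\PP$ lies
in the image of a bounded subset of $[0,1]^k\times Y^\perp\times\mathcal K$
under the map
$$
(t,P_1,\bx)\longmapsto\big(t,\ P_1+y(\phi_t+P_1+\psi^*,\bx)\big).
$$
By \eqref{eq:lip} this map is Lipschitz on bounded sets. Its domain lies in
a space of dimension
$$
k+(\dim\PP-D)+\ell(n-1)=\dim\PP+k-d.
$$
The slice therefore has finite $\Hau^{\dim\PP+k-d}$ measure. If $d>k$, its
projection to $\PP$ is a null set. If $d\leq k$, then by Eilenberg's
inequality \cite[2.10.25]{Fe} its fiber over almost every $P$ has finite
$\Hau^{k-d}$ measure.

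Since $Z$ is compact, both properties of the fibers are Borel conditions on
$\xi$. Fubini's theorem shows that, for almost every $\psi$, the set
$\{t\mid(t,\xi)\in Z\}$ is empty if $d>k$ and has finite $\Hau^{k-d}$ measure
if $d\leq k$. For almost every $\psi$ this holds simultaneously for the
countably many choices of $\ell$, $(m_i)$ and $\mathcal K$.

Finally, let $j\geq1$ be an integer and suppose that
$\Cod(u_{\phi_t+\psi})\geq j$. Then there are finitely many degenerate points
$x_i$ and integers $2\leq m_i\leq m(x_i)$ with $\sum_i\cod(m_i)\geq j$. Hence
$t$ belongs to one of the above sets with $d\geq j$. Taking $j=k+1$ gives the
first assertion, and taking $j\leq k$ gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take any configuration $\bx^0$, with $Y$ and $\U$ as in
Theorem~\ref{thm:hermite}. Apply Theorem~\ref{thm:finite} to a sequence of
cubes that exhausts $Y$. We obtain an entire function $\psi$ such that
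$\Deg(u_{\psi+y})$ is finite for all $y\in Y$.

Consider the Lipschitz map $g(\bx)=y(\psi,\bx)$ on a closed ball in $\U$. If
$g(\bx)=y$, then all the $x_i$ belong to $\Deg(u_{\psi+y})$. Thus $g$ has
finite fibers. A continuous map with finite fibers on a compact metric space
does not lower topological dimension, and a space of topological dimension
at least $j$ has positive $\Hau^j$ measure \cite[Chapters VI, VII]{HW}. Hence
the image of $g$ has positive $\Hau^{\ell(n-1)}$ measure. By the area
formula, there is an interior point $\bx^*$ at which $g$ is differentiable
with injective differential.

Let $Y_1\subset Y$ be a complement of the range of this differential. Its
dimension is $D-\ell(n-1)=k$. Identify $[0,1]^k$ with a cube in $Y_1$ centered
at the origin, and put
$$
\phi_t=\psi+g(\bx^*)+t.
$$
By \eqref{eq:equiv}, $y(\phi_t,\bx)=g(\bx)-g(\bx^*)-t$. This function of
$(t,\bx)$ vanishes at $(0,\bx^*)$ and has an invertible differential there.
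So it has no zeros on the boundary of a small ball about that point, and has
degree $\pm1$ on the ball. If $\delta$ is small, then by \eqref{eq:lip} the map
$(t,\bx)\mapsto y(\hat\phi_t,\bx)$ has the same degree. It therefore has a
zero, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prescribe}]
After a dilation we may assume that $x_i\in B_R'$ and look for $u$ in
$B_R^+$. Take $\bx^0=(x_1,\dots,x_\ell)$ and $m_i=N+1$, and choose $r_0$ so
small that $v_i$ is defined in $B^+_{3r_0}(x_i)$. For each $\psi$,
Proposition~\ref{prop:exist} gives $y(\psi)\in Y$ such that $f=\psi+y(\psi)$
satisfies \eqref{eq:match}. By Lemma~\ref{lem:lip}, $y(\psi)$ is continuous in
$\xi$. We claim that, for almost every $\psi$, the solution $u_f$ has no
degenerate points other than $x_1,\dots,x_\ell$.

Add a further point $x_0$ to the configuration, with $m_0=2$.
Proposition~\ref{prop:stab} provides a space $\hat Y$ of dimension $D+n$. It
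serves for all positions of $x_0$ in a small closed ball
$\mathcal K\subset B_R'\setminus\{x_1,\dots,x_\ell\}$. Countably many such
balls cover this set, so it is enough to treat one of them. The set of $\xi$
for which $\Deg(u_f)$ meets $\mathcal K$ is closed, by
Theorem~\ref{thm:hermite} for a single point.

Choose $\PP\supset Y+\hat Y$ and fix $\psi^*$. Let $Z$ be the set of those
$P\in\PP$ for which the obstacle $P+\psi^*$ satisfies \eqref{eq:match} and
produces a degenerate point $x_0\in\mathcal K$. Lemma~\ref{lem:lip}, for the
enlarged configuration, applies to any two elements of $Z$, since the $v_i$
cancel in the difference. Thus, on bounded parts of $Z$, the component of
$P$ in $\hat Y$ is a Lipschitz function of $x_0$ and of the component of $P$
in a complement of $\hat Y$. It follows that $Z$ is a countable union of
Lipschitz images of subsets of a space of dimension
$$
\dim\PP-(D+n)+(n-1)=\dim\PP-D-1.
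$$
As $\dim Y=D$, the set $Z+Y$ is null in $\PP$. If $\psi=P+\psi^*$ and
$\Deg(u_{\psi+y(\psi)})$ meets $\mathcal K$, then $P\in Z+Y$. The claim now
follows from Fubini's theorem.

Fix $\psi$ as in the claim. The obstacle $f$ is entire. Let $\tilde f$ be its
even harmonic extension and put $u=u_f-\tilde f$. This is a solution with
zero obstacle in $B_R^+$, with the same degenerate points as $u_f$. By
\eqref{eq:match}, $u-v_i$ has order $N+1$ at $x_i$. By \eqref{eq:growth}, its
root mean square over $B_r^+(x_i)$ is $O(r^{N+1}|\log r|^{1/2})$. Since $u$ and
$v_i$ are solutions with the same obstacle, the even reflection of $|u-v_i|$
is subharmonic. The mean value inequality gives the required pointwise
bound.
\end{proof}

\section*{Concluding remarks and open problems}

The results above determine how many degenerate points, and of which
multiplicities, can occur in generic families with a given number of
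parameters. They leave the following questions open.

\subsection*{Frequencies and blowups}
The multiplicity does not distinguish between the frequencies in an interval
$(2j+1,2j+2)$. We do not determine which of them occur, and we do not prove
uniqueness of blowups at such points. By Theorem~\ref{thm:prescribe},
neither problem becomes easier if the degenerate point is assumed to be
isolated: for $N$ larger than the frequency, $u$ has the same blowups at
$x_i$ as $v_i$.

\subsection*{Monotone families}
Our perturbation $\psi$ ranges over an infinite dimensional set. The theorems
of \cite{FRO,FT,CC} apply to almost every member of each fixed monotone
one-parameter family, which is a stronger form of genericity.
Theorem~\ref{thm:finite} shows that a generic Lipschitz one-parameter family
has at most countably many members with degenerate points. It does not
decide whether, for $n\geq5$, such members form a null set in \emph{every}
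monotone family.

\end{document}
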